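\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\ii}{\mathrm i}
\newcommand{\jj}{\mathrm j}
\newcommand{\e}{\mathbf e}
\newcommand{\fa}{\mathfrak a}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\P}{\mathbb P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A delocalization transition for the non-backtracking matrix\\ of the Erd\H{o}s--R\'enyi graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the non-backtracking matrix of the sparse Erd\H{o}s--R\'enyi graph with $N$ vertices and mean degree $d\gtrsim\log N$, and establish a sharp transition at $\frac{d}{\log N}=\frac{2}{1-\log 2}$. Above this value, every nontrivial eigenvalue is close to the circle of radius $\sqrt d$ and its eigenvectors are completely delocalized. Below it, vertices of degree less than $d/2$ create polynomially many eigenvalues inside the circle, near the imaginary axis. We compute their counting exponent and prove semilocalization of their eigenvectors. Away from the imaginary axis, complete delocalization holds on both sides of the transition.
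\end{abstract}

\section{Introduction}

Let $\mathbb G=\mathbb G(N,d/N)$ be the Erd\H{o}s--R\'enyi graph, in which any two of $N$ vertices are joined independently with probability $d/N$. Its \emph{non-backtracking matrix} $B$ acts on functions of oriented edges by
\[
(Bf)(x,y):=\sum_{z\sim y,\;z\ne x}f(y,z).
\]
We ask whether the eigenvectors of $B$ are spread over the whole graph, as measured by
\[
q(f):=\|f\|_\infty^2/\|f\|_2^2 .
\]
There are about $Nd$ oriented edges, so complete delocalization means $q(f)=N^{o(1)}/(Nd)$. We call the eigenvalues $0,\pm1$ and the Perron--Frobenius eigenvalue \emph{trivial}. The first three have eigenvectors carried by leaves and cycles.

The use of $B$ in spectral algorithms \cite{K13,MZN} is motivated by the localization of adjacency eigenvectors on vertices of large degree, which $B$ is expected to avoid. For the adjacency matrix this phenomenon is well understood. All eigenvectors are completely delocalized for $d\ge C\log N$ \cite{HKM}, and the optimal constant is $b_*=1/(\log4-1)\approx2.59$ \cite{ADK20,ADK22}.

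Most rigorous work on $B$ concerns its eigenvalues of largest modulus and their eigenvectors; see \cite{BLM,BBK,McK}. Wang and Wood \cite{WW} and Coste and Zhu \cite{CZ} described the rest of the spectrum: if $d\gg\log N$, all nontrivial eigenvalues have modulus $(1+o(1))\sqrt d$. Their arguments replace the degree matrix by a scalar, and therefore stop at the scale $d\asymp\log N$, where the degrees no longer concentrate. Complete delocalization for $B$ is known for random regular graphs \cite{ZZ}, where the eigenvectors of $B$ are explicit functions of those of the adjacency matrix. For irregular graphs there is no such reduction, and localized eigenvectors can occur \cite{Kaw}. We know of no earlier proof of complete delocalization in the bulk of the spectrum of $B$ for $\mathbb G(N,d/N)$, for any $d$.

We treat both the eigenvalues and the eigenvectors down to the scale $d\asymp\log N$. They undergo a transition at $d=b_\circ\log N$, where
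\[
b_\circ:=\frac2{1-\log2}\approx6.52 .
\]
Vertices of large degree indeed cause no localization, but vertices of \emph{small} degree do. Since $b_\circ>b_*$, there is a range of $d$ in which complete delocalization holds for the adjacency matrix and fails for $B$.

Our first result describes the delocalized region.

\begin{theorem}\label{thm:deloc}
Fix $\kappa>0$ and let $\kappa\log N\le d\le N/\log N$. With probability $1-o(1)$, the estimates
\begin{equation}\label{eq:main}
|\mu|=(1+o(1))\sqrt d,\qquad q(f)\le\frac{N^\kappa}{Nd}
\end{equation}
hold for every nontrivial eigenvalue $\mu$ of $B$ and every associated eigenvector $f$, provided that at least one of the following conditions is met.
\begin{enumerate}
\item $d\ge(b_\circ+\kappa)\log N$.
\item The distance from $\mu/\sqrt d$ to the segment $[-\ii,\ii]$ is at least $\kappa$.
\end{enumerate}
\end{theorem}

The second result describes the spectrum near the segment. Let $D_x$ be the degree of $x$, and set
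\[
h(a):=a\log a-a+1,\qquad \fa(t):=\frac{t^2}{1+t^2},\qquad \rho_b(t):=1-b\,h(\fa(t)).
\]
The function $\rho_b$ is strictly increasing on $[0,1]$, from $1-b$ to $1-b/b_\circ$.

\begin{theorem}\label{thm:out}
Fix $b>0$, $t\in(0,1)$ and $\gamma\in(0,1/4)$, and let $d=b\log N$. With probability $1-o(1)$, the nontrivial eigenvalues $\mu$ of $B$ with $|\mu|\le t\sqrt d$ have the following properties.
\begin{enumerate}
\item For each of them there is a vertex $x$ with $D_x<d/2$ such that
\[
\frac{\mu}{\sqrt d}=\pm\ii\sqrt{\frac{D_x}{d-D_x}}+o(1).
\]
\item Their number, with algebraic multiplicity, is $N^{\rho_b(t)+o(1)}$ if $\rho_b(t)>0$, and zero if $\rho_b(t)<0$.
\item Let $s:=|\mu|/\sqrt d\ge\gamma$ and let $f$ be an eigenvector for $\mu$. The edges $(x,y)$ with $|D_y/d-\fa(s)|\le\gamma$ carry a fraction $1-s^2+o(1)$ of $\|f\|_2^2$. Moreover, $q(f)\ge N^{-\rho_b(s)-o(1)}$.
\end{enumerate}
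\end{theorem}

Thus for $b<b_\circ$ there are polynomially many nontrivial eigenvalues whose eigenvectors satisfy $q(f)\ge N^{-1+b/b_\circ}$, and the constant $b_\circ$ is optimal for both estimates in \eqref{eq:main}. The poles of the Ihara zeta function are the reciprocals of the nonzero eigenvalues of $B$. Hence its nontrivial poles all have modulus $(1+o(1))d^{-1/2}$ if and only if $b\ge b_\circ$. We do not describe the eigenvectors with $\mu/\sqrt d=\pm\ii+o(1)$ for $b\le b_\circ$, nor those with $\mu=o(\sqrt d)$ for $b\le1$.

The threshold can be read off from an infinite tree whose root has degree $k$ and whose other vertices have degree $d$. For $|\mu|^2<d-1$, the square-summable radial solution of the Ihara--Bass equation away from the root is $(\mu/(d-1))^r$, where $r$ is the depth. It solves the equation at the root if $\mu^2=-(k-1)(d-1)/(d-1-k)$. This value satisfies $|\mu|^2<d-1$ exactly when $k<d/2$, and $b_\circ=1/h(1/2)$ is the threshold for the appearance of such degrees.

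To prove delocalization we use the quaternionic form of Hermitization \cite{FZ,BCC}. From \cite{ADK20} we take the principle that most neighbours of every vertex have a typical Green function, and from \cite{ADK22} the technique of bounding the Green function on an event defined by the extreme degrees. See \cite{AT} for a Hermitized analysis of the directed Erd\H{o}s--R\'enyi graph at this scale. In our problem the limiting self-consistent equation is degenerate on the whole circle, where it has a continuum of solutions. All of them, however, have the same modulus and the same real part, and we show that this information suffices. For Theorem~\ref{thm:out} we prove an approximate version of the functional equation relating $\mu$ and $d/\mu$. Counting the eigenvalues needs a further argument, because a non-Hermitian perturbation can move eigenvalues by $\log N$ times its norm \cite{Kah}.

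\paragraph{Notation.}
\emph{High probability} means probability $1-o(1)$. Implicit constants in $O(\cdot)$ and $\lesssim$ may depend on fixed parameters such as $\kappa$, but not on the parameters $\delta,\tau$ below unless we say so or add a subscript. A bound $O(\delta)$ that holds with high probability for every small constant $\delta$ may be written as $o(1)$. We use the Euclidean norm for vectors and the operator norm for matrices, also in error terms. We set $p:=d/N$ and $\e:=N^{-1/2}(1,\dots,1)^*$.

\section{Conditional delocalization and outliers for the Ihara--Bass matrix}

We first pass from edges to vertices and state three propositions. The theorems are deduced from them in Subsection~\ref{sec:pf}. Throughout, $\kappa\in(0,1/2)$ and $\kappa\log N\le d\le N/\log N$. This assumption is preserved when $\kappa$ is decreased.

Let $A$ be the adjacency matrix and $D=\diag(D_x)$. Define
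\[
H:=A/\sqrt d,\qquad \alpha=\diag(\alpha_x):=(D-1)/d,\qquad Q(w):=w^2-wH+\alpha .
\]
We always write $\mu=w\sqrt d$. The Ihara--Bass formula \cite{Bass} states that
\[
\det(\mu-B)=(\mu^2-1)^{|E|-N}\det(dQ(w)),
\]
where $|E|$ is the number of edges. Suppose that $Bf=\mu f$ with $\mu\ne\pm1$, and put $u_y:=\sum_{z\sim y}f(y,z)$. Then $\mu f(x,y)=u_y-f(y,x)$. Using this identity twice, and then summing over $y\sim x$, gives
\begin{equation}\label{eq:fu}
(\mu^2-1)f(x,y)=\mu u_y-u_x,\qquad Q(w)u=0 .
\end{equation}

By Lemma~\ref{lem:norm}, there is a constant $C_0$ such that the event
\[
\Omega:=\{\|A-d\,\e\e^*\|\le C_0\sqrt d\}
\]
has high probability. On $\Omega$ we have $\max_xD_x\lesssim d$ and $\|(\alpha-1)\e\|\lesssim d^{-1/2}$.

The first proposition covers a neighbourhood of the unit circle.

\begin{proposition}\label{pro:circle}
There is a constant $\tau>0$ such that, with high probability, the following holds for all $w$ with $||w|-1|\le\tau$. If
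\begin{equation}\label{eq:cond}
|\Re w|\ge\kappa\qquad\text{or}\qquad\min_x\alpha_x\ge\tfrac12+\kappa,
\end{equation}
then $q(u)\le N^{-1+2\kappa}$ for all nonzero $u\in\ker Q(w)$.
\end{proposition}

Away from the circle we remove the trivial zero $\mu=1$ of $\det Q$. Set
\begin{equation}\label{eq:tQ}
\tQ(w):=Q(w)+w(\sqrt d\,\alpha-w)\e\e^* .
\end{equation}
Then $\tQ=Q$ on $\e^\perp$, while $A\e=D\e$ gives $\tQ\e=(\alpha-w/\sqrt d)\e$ and $Q\e=(1-\mu)\tQ\e$. Hence $\det Q=(1-\mu)\det\tQ$. On $\Omega$ we have $\|\tQ(w)\|\lesssim1$ for bounded $w$. For $\delta\in(0,1/4)$, let $P$ be the coordinate projection onto
\[
\V:=\{x:|\alpha_x-1|>\delta\},
\]
and define the diagonal matrix
\[
\Phi(w):=\begin{cases}\alpha+w^2(1-\alpha)&\text{if }|w|<1,\\ w^2&\text{if }|w|>1.\end{cases}
\]

\begin{proposition}\label{pro:off}
For every small enough constant $\delta$, with high probability the following holds for all $w$ with $||w|-1|\ge\kappa$ and $|w|\le1/\kappa$.
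\begin{enumerate}
\item We have $\|u\|\lesssim\|\tQ u\|+\|Pu\|$ for all $u\in\mathbb C^N$.
\item There is a matrix $K$, depending on $w$, such that
\[
\|K\|\lesssim1,\qquad KP=P+O(\delta),\qquad KQ=\Phi P+O(\delta),\qquad K\tQ=\Phi P+O(\delta).
\]
\end{enumerate}
\end{proposition}

\begin{proposition}\label{pro:count}
Fix $b>0$ and $t\in(0,1)$ with $\rho_b(t)>0$, and let $d=b\log N$. With high probability, $\det\tQ$ has at most $N^{\rho_b(t)+o(1)}$ zeros in $\{|w|\le t\}$, and at least $N^{\rho_b(t)-o(1)}$ zeros in $\{t/4\le|w|\le t\}$.
\end{proposition}

These propositions are proved in Sections~\ref{sec:G}, \ref{sec:off} and \ref{sec:count}, respectively.

\subsection{Back to the edges -- proof of Theorems \ref{thm:deloc} and \ref{thm:out}}\label{sec:pf}

We need the following consequence of Proposition~\ref{pro:off}, which we prove after the two theorems.

\begin{lemma}\label{lem:loc}
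Fix $\kappa'>0$. With high probability, every nontrivial eigenvalue with $||w|-1|\ge\kappa'$ satisfies $w=\pm\ii\sqrt{D_x/(d-D_x)}+o(1)$ for some $x$ with $D_x<d/2$.
\end{lemma}

We also use the binomial tail estimate
\begin{equation}\label{eq:tail}
\P(\alpha_x\le a)=\exp\bigl(-d(h(a)+o(1))\bigr)\qquad\text{for fixed }a\in(0,1).
\end{equation}
Finally, if $Q(w)u=0$ and $\|u\|=1$, then $\langle u,Q(w)u\rangle=0$ is a quadratic equation for $w$ with real coefficients. Thus
\begin{equation}\label{eq:mod}
|w|^2=\langle u,\alpha u\rangle\qquad\text{if }w\notin\mathbb R .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:deloc}]
In case (i), \eqref{eq:tail} and a union bound give $\min_x\alpha_x\ge1/2+c$ with high probability, for a constant $c>0$. In both cases Lemma~\ref{lem:loc} therefore yields $|w|=1+o(1)$. In case (ii) this implies $|\Re w|\ge\kappa/2$.

Normalize $f$ so that $\|u\|=1$ in \eqref{eq:fu}. Proposition~\ref{pro:circle}, applied with a smaller $\kappa$, gives $\|u\|_\infty^2\le N^{-1+\kappa/2}$. By \eqref{eq:fu},
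\[
q(f)\le\Bigl(\frac{|\mu|+1}{|\mu|-1}\Bigr)^2\frac{\|u\|_\infty^2}{\langle u,Du\rangle}.
\]
Since $u$ vanishes on isolated vertices, $\langle u,Du\rangle\ge1$. If $d\ge(\log N)^2$, then all degrees exceed $d/2$ with high probability. In either case $\langle u,Du\rangle\ge d/(\log N)^2$, and \eqref{eq:main} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:out}]
Part (i) is contained in Lemma~\ref{lem:loc}. If $\rho_b(t)<0$, then by \eqref{eq:tail} we have $\min_x\alpha_x\ge\fa(t)+c$ with high probability for some $c>0$, and (i) excludes all nontrivial eigenvalues with $|w|\le t$. If $\rho_b(t)>0$, part (ii) follows from Proposition~\ref{pro:count} and the Ihara--Bass formula.

For (iii), let $\|u\|=1$ and $a:=\fa(s)$. By (i) we have $w=\pm\ii s+o(1)$, so that $\Phi=(1+s^2)(\alpha-a)+o(1)$. Proposition~\ref{pro:off} (ii) gives $\|(\alpha-a)Pu\|\lesssim\delta$. With \eqref{eq:mod} we find
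\[
1-s^2=\langle u,(1-\alpha)u\rangle=(1-a)\|Pu\|^2+O(\delta).
\]
The set $\mathcal R:=\{y:|D_y/d-a|\le\gamma\}$ lies in $\V$ and carries all of $\|Pu\|^2$ up to $O(\delta^2)$. Since $a/(1-a)=s^2$,
\[
\frac1d\sum_{y\in\mathcal R}D_y|u_y|^2=s^2(1-s^2)+O(\delta),\qquad \frac1d\sum_yD_y|u_y|^2=s^2+\frac1d .
\]
In \eqref{eq:fu}, the $\ell^2$-norm over edges of the term $u_x$ is $|\mu|^{-1}=o(1)$ times that of the term $\mu u_y$. As $\delta$ is arbitrary, this proves the first claim.

The number of edges pointing to $\mathcal R$ is at most $N^{1-bh(a+\gamma)+o(1)}$ by Lemma~\ref{lem:low}. This bound is uniform in $a$, by monotonicity and a finite grid. The first claim holds for arbitrarily small $\gamma$, and the bound on $q(f)$ follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loc}]
We first show that on $\Omega$ the nontrivial eigenvalues satisfy $|w|\le C$ for a large constant $C$. For non-real $w$ this follows from \eqref{eq:mod}. The matrix $w+\alpha/w-H$ is negative definite for $w\le-C$. For $w\ge C$ it is positive definite on $\e^\perp$ and strictly increasing in $w$, so it is singular at most once. Such a point corresponds to the eigenvalue of $B$ of largest modulus, which is trivial.

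We may assume that $\kappa'\le\min\{\kappa,1/C\}$ and apply Proposition~\ref{pro:off} with $\kappa'$. For a unit vector $u\in\ker\tQ(w)$ we get $\|Pu\|\gtrsim1$ and $\|\Phi Pu\|\lesssim\delta$. Hence $|\Phi_{xx}|\lesssim\delta$ for some $x$. For small $\delta$ this forces $|w|<1$. It also forces $\alpha_x<1/2-\kappa'/8$, since otherwise
\[
|\Phi_{xx}|\ge\alpha_x-(1-\kappa')|1-\alpha_x|\ge\kappa'/4 .
\]
Thus $w^2=-\alpha_x/(1-\alpha_x)+O(\delta)$, and $\delta$ is arbitrary.
\end{proof}

\section{Conditional Green function bound and proof of Proposition \ref{pro:circle}}\label{sec:G}

Let $\jj$ be the quaternion with $\jj^2=-1$ and $\jj z=\bar z\jj$ for $z\in\mathbb C$. The matrix $L:=Q(w)/w$ is complex symmetric. For $\eta>0$ define the quaternionic matrices
\[
M:=L+\eta\jj=w+\eta\jj+\alpha/w-H,\qquad G:=M^{-1}.
\]
Since $L^*=\bar L$, we have $M^*M=L^*L+\eta^2$, and $MM^*$ is its complex conjugate. Hence $G=(L^*L+\eta^2)^{-1}(L^*-\eta\jj)$ and $\|G\|\le1/\eta$. Taking the $\jj$-component of $G_{xx}$ gives the Ward estimate
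\begin{equation}\label{eq:ward}
\sum_y|G_{xy}|^2=\sum_y|G_{yx}|^2=\bigl((L^*L+\eta^2)^{-1}\bigr)_{xx}\le\frac{|G_{xx}|}\eta .
\end{equation}
In particular,
\begin{equation}\label{eq:uG}
|u_x|^2\le\eta|G_{xx}|\qquad\text{for every unit vector }u\in\ker L .
\end{equation}

Let $M^{(x)}$ and $G^{(x)}$ be the same matrices for the graph $\mathbb G-x$, formed with the degrees of $\mathbb G-x$ and the same $d$. They are independent of the edges at $x$, and \eqref{eq:ward} holds for $G^{(x)}$ as well. Let $\Gamma=\Gamma(w,\eta)$ be the largest modulus of an entry of $G$ or of any $G^{(x)}$. For a small constant $\tau$, set
\[
\mathbf S:=\{(w,\eta):||w|-1|\le\tau,\ N^{-1+\kappa}\le\eta\le\tau\},\qquad \Xi:=\Omega\cap\{\Gamma\le2/\tau\},\qquad\eps:=(\log N)^{-1/2}.
\]
An estimate holds \emph{with very high probability on $\Xi$} if, for each constant $\nu$, it holds on $\Xi$ outside an event of probability $O(N^{-\nu})$, uniformly in $(w,\eta)\in\mathbf S$. Constants multiplying powers of $\eps$ may depend on $\nu$.

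\begin{lemma}[Self-consistent equation]\label{lem:sc}
Let $s:=\frac1N\sum_xG_{xx}$ and $\zeta:=w+w^{-1}+\eta\jj-s$. With very high probability on $\Xi$, we have for all $x$ and all $y,z\ne x$
\begin{gather}
G_{xy}=O_\tau(\eps),\qquad G_{yz}-G^{(x)}_{yz}=O_\tau(\eps^2),\label{eq:offd}\\
s=\zeta^{-1}+O_\tau(\eps),\qquad\bigl|(G_{xx})^{-1}-(1-\alpha_x)(w+\eta\jj)-\alpha_x\zeta\bigr|\le2\tau .\label{eq:sc}
\end{gather}
\end{lemma}

Before proving the lemma we use it to bound $\Gamma$.

\begin{proof}[Proof of Proposition \ref{pro:circle}]
Suppose that $\Omega$, \eqref{eq:cond}, \eqref{eq:offd} and \eqref{eq:sc} hold, and let $\theta:=\arg w$. Then
\[
\zeta+\zeta^{-1}=2\cos\theta+O(\tau).
\]
Every quaternion lies in a real subalgebra isomorphic to $\mathbb C$. Solving the quadratic equation in that subalgebra gives
\[
|\zeta|=1+O(\sqrt\tau),\qquad\Re\zeta=\Re w+O(\sqrt\tau).
\]
We estimate $(G_{xx})^{-1}$ in \eqref{eq:sc} once by its real part and once by the triangle inequality. For small $\tau$, this yields
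\[
|G_{xx}|^{-1}\ge\max\{|\Re w|,\ \alpha_x-|1-\alpha_x|\}-O(\sqrt\tau)\ge\kappa/2 .
\]
With \eqref{eq:offd} we get $\Gamma\le3/\kappa\le1/\tau$. Thus, on $\Omega$ and under \eqref{eq:cond}, the bound $\Gamma\le2/\tau$ implies $\Gamma\le1/\tau$ with very high probability.

Choose $N^{-3}$-nets of the annulus $||w|-1|\le\tau$, of its part $|\Re w|\ge\kappa$, and of the range of $\eta$. By a union bound, the implication holds at all net points with high probability. At $\eta=\tau$ we have $\Gamma\le1/\tau$ deterministically. On $\Omega$, the function $\Gamma$ is $O(N^2)$-Lipschitz on $\mathbf S$. Decreasing $\eta$ step by step, we conclude that $\Gamma\le2/\tau$ at all points of $\mathbf S$ where \eqref{eq:cond} holds. Now apply \eqref{eq:uG} with $\eta=N^{-1+\kappa}$.
\end{proof}

\subsection{Proof of the self-consistent equation -- Lemma \ref{lem:sc}}

We use Freedman's inequality \cite[Theorem 1.6]{Fr}, applied to the four real components. If $\xi_i$ are quaternionic martingale differences with $|\xi_i|\le\Delta$ and sum of conditional variances $V$, then
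\begin{equation}\label{eq:Fr}
\P\Bigl(\Bigl|\sum_i\xi_i\Bigr|\ge2\lambda\Delta,\ V\le v\Bigr)\le8\Bigl(\frac{3v}{\lambda\Delta^2}\Bigr)^{\lambda}\qquad(\lambda,v>0).
\end{equation}
Step 1 below is a variant of the multilinear large deviation estimates of \cite{HKM}. In this subsection implicit constants may depend on $\tau$ and $\nu$.

\begin{proof}[Proof of Lemma \ref{lem:sc}]
Fix $x$. Let $S$ be its set of neighbours, $T:=G^{(x)}$, and $D'_y$ the degrees in $\mathbb G-x$. On $\Xi$ we have
\[
\max_{y,z}|T_{yz}|\le2/\tau,\qquad\sum_y(D'_y-d)^2\le(C_0+1)^2Nd .
\]
These two conditions depend only on $\mathbb G-x$. In Steps 1--3 we condition on a graph $\mathbb G-x$ that satisfies them. By \eqref{eq:ward}, every row and column $(a_y)$ of $T$ obeys
\begin{equation}\label{eq:a}
\max_y|a_y|\lesssim1,\qquad\frac1N\sum_y|a_y|^2\lesssim N^{-\kappa}.
\end{equation}

\emph{Step 1: centred sums.} Let $X_y:=(A_{xy}-p)/\sqrt d$ and $\psi:=d^{-1/2}+N^{-\kappa/4}\lesssim\eps$. For a vector satisfying \eqref{eq:a}, apply \eqref{eq:Fr} with $\Delta\asymp\psi$ and a large constant $\lambda$. This gives, with very high probability,
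\begin{equation}\label{eq:lin}
\Bigl|\sum_yX_ya_y\Bigr|\lesssim\psi .
\end{equation}
Next, write $\sum_{y\ne z}X_yT_{yz}X_z=\sum_zX_zb_z$ with $b_z:=\sum_{y<z}X_y(T_{yz}+T_{zy})$. By \eqref{eq:lin}, $\max_z|b_z|\lesssim\psi$. On $\Omega$ we have $\sum_y|X_y|\lesssim\sqrt d$, so Minkowski's inequality and \eqref{eq:a} give
\[
\frac1N\sum_z|b_z|^2\lesssim\min\{\psi^2,dN^{-\kappa}\}\lesssim N^{-\kappa/2}.
\]
Applying \eqref{eq:Fr} to $X_zb_z\mathbf 1_{|b_z|\le1}$ with $\Delta\asymp\eps$ yields $\sum_zX_zb_z=O(\eps)$. Since $X_y^2=((1-2p)A_{xy}+p^2)/d$ and $p\le\eps$, we obtain
\begin{equation}\label{eq:quad}
X^*TX=\frac1d\sum_{y\in S}T_{yy}+O(\eps).
\end{equation}

\emph{Step 2: the mean.} Write $v:=d^{-1/2}\mathbf 1_S=X+m$, where $m:=\sqrt d\,N^{-1}\mathbf 1$. We have $M^{(x)}\mathbf 1=-\sqrt d\,\mathbf 1+r$, with
\[
r_y=w+\eta\jj+\frac{D'_y-1}{dw}-\frac{D'_y-d}{\sqrt d},\qquad\|r\|\lesssim\sqrt N .
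\]
Hence $Tm=N^{-1}(Tr-\mathbf 1)$. As $M^{(x)}$ is symmetric, also $m^*T=N^{-1}(r^\top T-\mathbf 1^\top)$. By Cauchy--Schwarz and \eqref{eq:a}, all entries of these two vectors are $O(N^{-\kappa/2})$. Consequently
\[
m^*Tm=N^{-1}(r^\top Tm-\mathbf 1^\top m)=O(N^{-\kappa/2}),
\]
and \eqref{eq:lin} applies to $X^*Tm$ and $m^*TX$. Together with Step 1, this gives
\begin{equation}\label{eq:vTv}
v^*Tv=\frac1d\sum_{y\in S}T_{yy}+O(\eps),\qquad\|Tv\|_\infty+\|v^*T\|_\infty\lesssim\eps .
\end{equation}

\emph{Step 3: the degrees of the neighbours.} The minor of $M$ obtained by deleting $x$ equals $M^{(x)}$ plus the scalar $(dw)^{-1}$ on the diagonal entries in $S$. Let $\widehat T$ be its inverse. Applying \eqref{eq:lin} to the moduli of the entries of $T$, we find for every $y$
\begin{equation}\label{eq:row}
\sum_{z\in S}(|T_{yz}|+|T_{zy}|)\lesssim\sqrt d\,\eps+dN^{-\kappa/2}\lesssim d\eps^2 .
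\end{equation}
By the Schur test, $\|T_{SS}\|=o(d)$, and so $\|(dw+T_{SS})^{-1}\|\lesssim1/d$. Let each of $a,a'$ be either $v$ or a coordinate vector. By \eqref{eq:vTv}, \eqref{eq:row} and $|S|\lesssim d$, the restrictions of $a^*T$ and $Ta'$ to $S$ have norm $O(\sqrt d\,\eps)$. The Woodbury formula therefore gives
\[
a^*(\widehat T-T)a'=-(a^*T)_S\,(dw+T_{SS})^{-1}(Ta')_S=O(\eps^2).
\]
We insert this and \eqref{eq:vTv} into the Schur complement identities
\[
(G_{xx})^{-1}=M_{xx}-v^*\widehat Tv,\quad G_{xy}=G_{xx}(v^*\widehat T)_y,\quad G_{yz}=\widehat T_{yz}+(\widehat Tv)_yG_{xx}(v^*\widehat T)_z .
\]
After a union bound over $x$ we obtain \eqref{eq:offd} and, with $g_x:=G_{xx}$,
\begin{equation}\label{eq:rec}
g_x^{-1}=w+\eta\jj+\frac{\alpha_x}w-\frac1d(Ag)_x+O(\eps)\qquad\text{for all }x .
\end{equation}

\emph{Step 4: most vertices are typical.} Write \eqref{eq:rec} as $g_x^{-1}=\zeta+\mathcal E_x$, where
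\[
\mathcal E_x=\frac{\alpha_x-1}w-\frac1d\bigl((A-d\,\e\e^*)g\bigr)_x+O(\eps).
\]
On $\Xi$ we have $\frac1N\sum_x|\mathcal E_x|^2\lesssim\eps^2$. Averaging $1=\zeta g_x+\mathcal E_xg_x$ over $x$ gives $\zeta s=1+O(\eps)$. Since $|s|\le2/\tau$, we get $|\zeta|\gtrsim1$ and the first estimate in \eqref{eq:sc}. Subtracting the averaged identity from the original one gives
\begin{equation}\label{eq:var}
\frac1N\sum_x|g_x-s|^2\lesssim\eps^2 .
\end{equation}

\emph{Step 5: every vertex has a typical neighbourhood.} Let $s^{(x)}$ be the average of the diagonal entries of $G^{(x)}$, and put $a_y:=G^{(x)}_{yy}-s^{(x)}$, so that $\sum_ya_y=0$. By \eqref{eq:offd} and \eqref{eq:var}, we have $s^{(x)}=s+O(\eps^2)$ and
\[
\max_y|a_y|\le4/\tau,\qquad\frac1N\sum_y|a_y|^2\le\eps .
\]
The two displayed conditions depend only on $\mathbb G-x$. Given any graph $\mathbb G-x$ satisfying them, apply \eqref{eq:Fr} to $(A_{xy}-p)a_y/d$ with $\Delta=4/(\tau d)$, variance bound $\eps/d$ and $\lambda=\tau^2d/8$. The conditional probability that $|\frac1d\sum_{y\in S}a_y|\ge\tau$ is at most $8(2\eps)^{\tau^2d/8}$. This is smaller than any power of $1/N$, because $\eps\to0$ and $d\ge\kappa\log N$. Hence $|\frac1d(Ag)_x-\alpha_xs|\le\tau+O(\eps)$ for all $x$. Inserting this into \eqref{eq:rec} proves the second estimate in \eqref{eq:sc}.
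\end{proof}

\section{Approximate functional equation and proof of Proposition \ref{pro:off}}\label{sec:off}

Let $(A_k)_{xy}$ be the number of non-backtracking walks of length $k$ from $x$ to $y$. Put $U_k:=d^{-k/2}A_k$ and $R:=\lceil1/\delta\rceil$.

\begin{lemma}[Walks from vertices of atypical degree]\label{lem:walk}
With high probability, for $0\le k\le R$,
\[
\|PU_k\|\lesssim1,\qquad PU_kP=\mathbf 1_{k=0}P+o(1),\qquad\|PU_k\e\|+\sqrt d\,\|PU_k\alpha\e\|=o(1).
\]
\end{lemma}

The lemma is proved at the end of the section.

\begin{proof}[Proof of Proposition \ref{pro:off}]
Put $\beta:=\alpha-1$. For (i), write $u=v+c\e$ with $v\perp\e$. Then
\begin{equation}\label{eq:dec}
\tQ u-\beta u=(1+w^2-wH)v+c(1-w/\sqrt d)\e .
\end{equation}
By Lemma~\ref{lem:norm}, $|\langle v,Hv\rangle|\le(2+o(1))\|v\|^2+\|v\|\|\beta v\|$. For $\lambda\in[-2,2]$, both roots of $1+w^2-\lambda w$ lie on the unit circle, so $|1+w^2-\lambda w|\ge\kappa^2$. Taking the inner product of \eqref{eq:dec} with $v$, and using $\|\beta\e\|=o(1)$, we find
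\[
\|v\|\lesssim\|\tQ u\|+\|\beta u\|+o(1)\|u\| .
\]
Since $\|Hv\|\lesssim\|v\|$ on $\Omega$, \eqref{eq:dec} gives the same bound for $|c|$. Finally $\|\beta u\|\lesssim\|Pu\|+\delta\|u\|$, and (i) follows for small $\delta$.

For (ii), consider the reversed polynomial $Q^\vee(z):=1-zH+z^2\alpha$. It satisfies
\begin{equation}\label{eq:fe}
Q(w)=w^2Q^\vee(1/w)=Q^\vee(w)+(1-w^2)\beta .
\end{equation}
The usual recursion for non-backtracking walks reads $U_{k+1}=U_kH-U_{k-1}\alpha-\mathbf 1_{k=1}/d$ for $k\ge1$. It implies
\[
\sum_{k<R}z^kU_k\,Q^\vee(z)=1-\frac{z^2}d-z^RU_R+z^{R+1}U_{R-1}\alpha .
\]
For $|z|\le\frac1{1+\kappa}$, set $K_z:=P\sum_{k<R}z^kU_k$. As $|z|^R\lesssim\delta$, Lemma~\ref{lem:walk} gives
\[
\|K_z\|\lesssim1,\qquad K_zP=P+o(1),\qquad K_zQ^\vee(z)=P+O(\delta).
\]
Moreover $K_z\beta=P\beta+O(\delta)$, because $\|(1-P)\beta\|\le\delta$.

Take $K=K_{1/w}$ if $|w|>1$ and $K=K_w$ if $|w|<1$. The two identities in \eqref{eq:fe} give $KQ=\Phi P+O(\delta)$ in the respective cases; note that $1+(1-w^2)\beta=\alpha+w^2(1-\alpha)$. By \eqref{eq:tQ} and the last estimate of Lemma~\ref{lem:walk}, $K(\tQ-Q)=o(1)$.
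\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:walk}]
If $d\ge(\log N)^2$, then $\V$ is empty with high probability. Otherwise we work on $\Omega$ and on the event of Lemma~\ref{lem:ball}. Thus $|\V|\le N^{1-c}$, and each ball of radius $2R$ contains at most one cycle and $O_\delta(1)$ vertices of $\V$.

A non-backtracking walk of length at most $2R$ from $x$ to $y$ stays in such a ball, and it cannot enter a pendant tree that contains neither $x$ nor $y$. It is therefore confined to a subgraph of maximal degree at most four, and there are $O_\delta(1)$ such walks. Hence $\|PA_kP\|=O_\delta(1)$, which proves the second estimate. The third holds because the vectors in question have at most $|\V|$ nonzero entries, each of size $N^{-1/2+o(1)}$.

For the first estimate, let $k\ge1$. The entry $(A_kA_k^*)_{xy}$ counts pairs of non-backtracking walks of length $k$, starting at $x$ and $y$, with a common endpoint. If the two walks differ, delete their longest common final segment, which has length less than $k$. What remains is a non-backtracking walk from $x$ to $y$. So there are $O_\delta(d^{k-1})$ pairs of different walks.

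Pairs of equal walks occur only for $x=y$. At most $D_x((1+\delta)d)^{k-1}\lesssim d^k$ walks from $x$ have no interior vertex in $\V$, and $O_\delta(d^{k-1})$ walks have one. Each row of $PA_kA_k^*P$ has $O_\delta(1)$ nonzero entries, so its row sums are $O(d^k)+O_\delta(d^{k-1})$. This proves the first estimate.
\end{proof}

\section{Counting the outliers and proof of Proposition \ref{pro:count}}\label{sec:count}

In this section $d=b\log N$. Fix $0<t_1<t_2<1$ and set
\[
\W:=\{x:\alpha_x\le\fa(t_2)\},\qquad\ell:=(\log N)^{-2},\qquad R_N:=\lceil(\log\log N)^2\rceil .
\]
Call $x\in\W$ \emph{solitary} if the ball of radius $R_N$ around $x$ is a tree and contains no other vertex of $\W$. Let $I$ be the set of solitary vertices and $J:=\W\setminus I$. Define the Schur complement
\begin{equation}\label{eq:F}
F:=\tQ_{\W\W}-\tQ_{\W\W^c}(\tQ_{\W^c\W^c})^{-1}\tQ_{\W^c\W}.
\end{equation}

\begin{lemma}[Reduction to the vertices of small degree]\label{lem:F}
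Fix $t'<t_1$. The following holds with high probability.
\begin{enumerate}
\item For $|w|\le t_1$, the matrix $\tQ_{\W^c\W^c}$ is invertible and $F=\Phi_{\W\W}+o(1)$ uniformly. In particular, $\det F$ and $\det\tQ$ have the same zeros in this disc.
\item There are even polynomials $p_x$ with real coefficients such that $F=\diag(p_x(w))_{x\in I}\oplus F_{JJ}+O(\ell^4)$ for $|w|\le t'$.
\end{enumerate}
\end{lemma}

The second ingredient is deterministic. It shows that a small block $J$, about which little is known, cannot destroy the zeros produced by $I$.

\begin{lemma}[Persistence of zeros]\label{lem:zeros}
Fix $t_0\in\mathbb R$ and $r>0$. For each $N$, let $Z(z)$ be an analytic matrix function on $\mathcal D:=\{|z-t_0|<r\}$, indexed by $I\sqcup J$ with $|I|\le N$. Assume the following, uniformly on $\mathcal D$.
\begin{enumerate}[label=(\alph*)]
\item $Z=\diag(\phi_x)_{x\in I}\oplus Z_{JJ}+O(\ell^4)$.
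\item Each $\phi_x$ is analytic and real on the real axis, with $\Re\phi_x'\gtrsim1$ and $|\phi_x'|\lesssim1$.
\item $\|Z_{JJ}\|\lesssim1$, and $\|(Z_{JJ})^{-1}\|\lesssim1$ when $|\Im z|=r/4$.
\end{enumerate}
Let $n_0$ be the number of $x\in I$ such that $\phi_x$ has a zero in $[t_0-r/4,t_0+r/4]$. If $n_0\ge\ell^{-4}(1+|J|)$, then for large $N$ the number of zeros of $\det Z$ in $\mathcal D$ is $\gtrsim\ell n_0$.
\end{lemma}

We first combine the two lemmas and then prove them.

\begin{proof}[Proof of Proposition \ref{pro:count}]
For the upper bound, take $t<t_1<t_2$. By Lemma~\ref{lem:F} (i), there is a constant $C$ such that $|\det F|\le C^{|\W|}$ on $\{|w|\le t_1\}$ and $|\det F(t)|\ge C^{-|\W|}$. Apply Jensen's formula after an automorphism of the disc that moves $t$ to the centre. It shows that $\det F$ has $O(|\W|)$ zeros in $\{|w|\le t\}$. By Lemma~\ref{lem:low}, $|\W|\le N^{\rho_b(t_2)+o(1)}$, and $t_2$ is arbitrarily close to $t$.

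For the lower bound, take $t_0\in(t/2,t)$ with $\rho_b(t_0)>0$. Since $\rho_b<1$, we can choose $t_0<t_1<t_2<t$ with $2\rho_b(t_2)-1<\rho_b(t_0)$. Let $r:=(t_1-t_0)/3$ and $t':=t_0+2r$, and set $Z(z):=-F(\ii z)$ and $\phi_x(z):=-p_x(\ii z)$. By Lemma~\ref{lem:F}, condition (a) holds, $\phi_x$ is real on the real axis, and for $|z|\le t'$
\[
\phi_x(z)=(1-\alpha_x)z^2-\alpha_x+o(1),\qquad Z_{JJ}(z)=\bigl((1-\alpha)z^2-\alpha\bigr)_{JJ}+o(1).
\]
On $\mathcal D$ we have $\Re z\ge t_0/2$. Thus (b) follows from Cauchy's estimate, and (c) follows by taking imaginary parts.

If $x\in I$ and $\fa(t_0-r/8)<\alpha_x\le\fa(t_0)$, then $\phi_x$ changes sign on $[t_0-r/4,t_0+r/4]$. Lemma~\ref{lem:low} therefore gives $|J|\le N^{\rho_b(t_0)-c}$ for some $c>0$, and $n_0\ge N^{\rho_b(t_0)-o(1)}$. By Lemma~\ref{lem:zeros}, $\det F$ has at least $N^{\rho_b(t_0)-o(1)}$ zeros in $\ii\mathcal D\subset\{t/4\le|w|\le t\}$. Finally, $t_0$ is arbitrarily close to $t$.
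\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:F}]
We apply Proposition~\ref{pro:off} with $\kappa<1-t_1$. For $u\in\mathbb C^N$, write $\tQ u=\xi+\xi'$, with $\xi$ supported on $\W\subset\V$ and $\xi'$ on $\W^c$. Multiplying by $K$ gives
\begin{equation}\label{eq:xi}
\|\xi-\Phi Pu\|\lesssim\|\xi'\|+\delta\|u\| .
\end{equation}
For $x\notin\W$ and $|w|\le t_1$ we have $|\Phi_{xx}|\ge\alpha_x-t_1^2|1-\alpha_x|\gtrsim1$. Restricting \eqref{eq:xi} to $\W^c$ and to $\W$, we deduce
\[
\|Pu\|+\|\xi\|\lesssim\|u_\W\|+\|\xi'\|+\delta\|u\| .
\]
For small $\delta$, Proposition~\ref{pro:off} (i) then yields $\|u\|\lesssim\|u_\W\|+\|\xi'\|$. The case $u_\W=0$ proves the invertibility. Given $u_\W$, we may thus choose $u_{\W^c}$ so that $\xi'=0$. Then $\xi=Fu_\W$, and \eqref{eq:xi} gives $F=\Phi_{\W\W}+O(\delta)$. This proves (i).

For (ii), let $F^\circ$ be defined as in \eqref{eq:F} with $Q$ in place of $\tQ$. For $|w|\le1/d$, the matrices $Q-\alpha$ and $\tQ-\alpha$ have absolute row and column sums $o(1)$, and $\alpha_x\gtrsim1$ on $\W^c$. So all factors in the definitions of $F$ and $F^\circ$ have bounded absolute row and column sums. The entries of $\tQ-Q$ are $O(1/N)$. By the resolvent identity, so are those of $F-F^\circ$. Hence
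\[
\|F-F^\circ\|\lesssim|\W|/N\le N^{-c}\qquad(|w|\le1/d).
\]
By Cauchy's estimate, the Taylor coefficients at zero satisfy $\|F_k-F^\circ_k\|\lesssim d^kN^{-c}$. By (i), they also satisfy $\|F_k\|\lesssim t_1^{-k}$. Since $d^{R_N}=N^{o(1)}$ and $(t'/t_1)^{R_N}=o(\ell^4)$,
\[
F(w)=\sum_{k\le R_N}F^\circ_kw^k+O(\ell^4)\qquad(|w|\le t').
\]

Now expand $F^\circ$ in a Neumann series in $wH$. All other factors are diagonal and even in $w$. Thus $(F^\circ_k)_{xy}$ is real, and it vanishes unless $x$ and $y$ are joined by a walk whose length is at most $k$ and has the parity of $k$. If $k\le R_N$ and one of $x,y$ is solitary, this forces $x=y$ and $k$ even. We may therefore take $p_x(w):=\sum_{k\le R_N}(F^\circ_k)_{xx}w^k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zeros}]
By (b), $|\Im\phi_x(z)|\gtrsim|\Im z|$, and $\phi_x$ is increasing on the real axis. So $\phi_x$ has at most one zero $z_x$ in $\mathcal D$, which is real and simple.

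\emph{Choice of a window.} Let $n(s):=\#\{x:|z_x-s|\le\ell\}$. Some $s\in[t_0-r/4,t_0+r/4]$ satisfies $n(s)\gtrsim\ell n_0$. As long as there is a real $s'$ with $|s'-s|\le3\ell$ and $n(s')>2n(s)$, replace $s$ by $s'$. This stops after at most $\log_2N$ steps, at a point with $|s-t_0|\le r/3$. Put
\[
I_1:=\{x:|z_x-s|\le4\ell\},\qquad I_2:=I\setminus I_1,\qquad n:=|I_1| .
\]
Then $\ell n_0\lesssim n(s)\le n\le8n(s)$, and hence $|J|\lesssim\ell^3n$.

On the disc $|z-s|<3\ell$, condition (b) gives $|\phi_x|\lesssim\ell$ for $x\in I_1$ and $|\phi_x|\gtrsim\ell$ for $x\in I_2$. Thus $\|(Z_{I_2I_2})^{-1}\|\lesssim1/\ell$ there, and the Schur complement of this block in $Z$ is
\[
Y=\diag(\phi_x)_{x\in I_1}\oplus Z_{JJ}+O(\ell^4).
\]
In this disc, $\det Y$ has the same zeros as $\det Z$. For $|\omega|<3$ define the subharmonic functions
\[
\Psi(\omega):=\frac1n\log\frac{|\det Y(s+\ell\omega)|}{\ell^n},\qquad\Psi_0(\omega):=\frac1n\sum_{x\in I_1}\log\frac{|\phi_x(s+\ell\omega)|}\ell .
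\]
Both are bounded above by a constant; for $\Psi$ this follows from Hadamard's inequality. Also $\Psi_0(\omega)\ge\log|\Im\omega|-O(1)$.

\emph{Comparison off the real axis.} For $z\in\mathcal D$ with $|\Im z|\ge\ell^2$ we have $\|(Z_{II})^{-1}\|\lesssim\ell^{-2}$. In this region
\[
\sigma:=\det Z/\det Z_{II}=\det\bigl(Z_{JJ}+O(\ell^6)\bigr)
\]
is analytic. By (c), $\log|\sigma|\le C|J|$ throughout the region, and $\log|\sigma(s\pm\ii r/4)|\ge-C|J|$. Let $\mathcal D_\pm\subset\mathcal D$ be the discs with centres $s\pm\ii r/4$ and radius $r/4-\ell^2$. The sub-mean value inequality gives
\[
\int_{\mathcal D_\pm}\bigl|\log|\sigma|\bigr|\lesssim|J| .
\]
If $z=s+\ell\omega\in\mathcal D_\pm$ and $|\omega|<3$, then $\det Y=\sigma\det Y_{I_1I_1}$, and so $\Psi-\Psi_0=\frac1n\log|\sigma|+O(\ell^2)$. The integral of $|\Psi-\Psi_0|$ over these $\omega$ is therefore $O(|J|/(n\ell^2)+\ell^2)=o(1)$. For large $N$, these $\omega$ cover any given compact subset of $\{|\omega|<3\}\setminus\mathbb R$. Hence $\Psi-\Psi_0\to0$ in measure.

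\emph{Conclusion.} We use the following compactness theorem \cite[Theorem 4.1.9]{Ho}: a sequence of subharmonic functions on a domain that is uniformly bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$. The lower bound on $\Psi_0$ and the convergence in measure exclude the first alternative for every subsequence of $\Psi_0$ or $\Psi$. Both sequences are thus relatively compact in $L^1_{\rm loc}$, and $\Psi-\Psi_0\to0$ in $L^1_{\rm loc}$.

Let $0\le\chi\le1$ be smooth, equal to one on $|\omega|\le1$, and supported in $|\omega|\le2$. Integrating $\Psi-\Psi_0$ against the Laplacian of $\chi$ gives
\[
\sum_{z:\,\det Z(z)=0}\chi\Bigl(\frac{z-s}\ell\Bigr)=\sum_{x\in I_1}\chi\Bigl(\frac{z_x-s}\ell\Bigr)+o(n)\ge n(s)-o(n)\gtrsim\ell n_0 .\qedhere
\]
\end{proof}

\appendix
\section{Basic estimates on the graph}

The first bound of the next lemma goes back to \cite{FO}. The second is a form of an inequality from \cite{ADK19,ADK20}; we include its short derivation from \cite{BBK}.

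\begin{lemma}\label{lem:norm}
With high probability, $\|A-d\,\e\e^*\|\lesssim\sqrt d$, and
\[
|\langle v,Hv\rangle|\le\langle v,(1+\alpha)v\rangle+o(1)\|v\|^2\qquad\text{for all }v\perp\e .
\]
\end{lemma}

\begin{proof}
Let $W:=(A-\mathbb EA)/\sqrt d=H-\sqrt d\,\e\e^*+o(1)$ and $\mathfrak q:=\min\{\sqrt d,N^{1/10}\}$. By \cite[Theorem 2.7 and (2.4)]{BBK}, $\|W\|\le3+C\sqrt{\log N}/\mathfrak q$ with high probability. This is the first bound.

By \cite[Theorem 2.5]{BBK}, for $\lambda>1$ the weighted non-backtracking matrix of $W$ has spectral radius less than $\lambda$ with probability at least $1-CN^{3-c\mathfrak q\log\lambda}$. This tends to one for a suitable $\lambda=1+o(1)$. By \cite[Lemma 4.1]{BBK}, a real $z$ with $|z|\ge1$ is an eigenvalue of that matrix if and only if the symmetric matrix with entries
\[
\mathbf 1_{x=y}\Bigl(1+\sum_k\frac{W_{xk}^2}{z^2-W_{xk}^2}\Bigr)-\frac{zW_{xy}}{z^2-W_{xy}^2}
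\]
is singular. This symmetric matrix tends to the identity as $|z|\to\infty$, so by continuity it is positive definite at $z=\pm\lambda$. We have $|W_{xy}|\le d^{-1/2}$ and $\sum_kW_{xk}^2=\alpha_x+o(1)\lesssim1$. By the Schur test, the matrix equals $1+\alpha\mp W+o(1)$ at $z=\pm\lambda$, and the second bound follows.
\end{proof}

\begin{lemma}\label{lem:ball}
Fix $\delta>0$ and $R\in\mathbb N$, and let $d\le(\log N)^2$. There are constants $c,m>0$ such that, with high probability, $|\V|\le N^{1-c}$ and every ball of radius $2R$ contains at most one cycle and fewer than $m$ vertices of $\V$.
\end{lemma}

\begin{proof}
By Chernoff's bound, a binomial variable with mean $d+o(1)$ differs from $d$ by more than $\delta d/2$ with probability at most $N^{-2c}$, for some $c>0$. Markov's inequality gives the bound on $|\V|$.

A ball with two cycles contains a subgraph with $k=O(R)$ vertices and $k+1$ edges. The expected number of such subgraphs is $N^{-1+o(1)}$.

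If a ball contains $m$ vertices of $\V$, then they lie on a subtree of $\mathbb G$ with at most $2Rm+1$ vertices. The expected number of trees of this size is $N^{1+o(1)}$. For a given tree, the numbers of neighbours outside the tree of its vertices are independent of each other and of the edges of the tree. The event therefore has probability at most $N^{1-2cm+o(1)}$, which tends to zero for large $m$.
\end{proof}

\begin{lemma}\label{lem:low}
Let $d=b\log N$, fix $a\in(0,1)$, and put $\W:=\{x:\alpha_x\le a\}$ and $\rho:=1-bh(a)$. With high probability, $|\W|\le N^{\rho+o(1)}$, and $|\W|\ge N^{\rho-o(1)}$ if $\rho>0$. Moreover, at most $N^{\max\{2\rho-1,0\}+o(1)}$ vertices of $\W$ fail to be solitary.
\end{lemma}

\begin{proof}
By \eqref{eq:tail}, $\pi:=\P(x\in\W)=N^{\rho-1+o(1)}$. Conditioning on the absence of the edge $xy$ shows that $\P(x,y\in\W)\le(1-p)^{-2}\pi^2$ for $x\ne y$. The bounds on $|\W|$ follow from the inequalities of Markov and Chebyshev.

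The event $\{x,y\in\W\}$ is decreasing, while the presence of a given path is increasing. By Harris' inequality and $d^{R_N}=N^{o(1)}$, the expected number of paths of length between $1$ and $R_N$ with both ends in $\W$ is at most $N^{1+o(1)}\pi^2=N^{2\rho-1+o(1)}$.

If the ball of radius $R_N$ around $x$ is not a tree, then it contains a cycle joined to $x$ by a path, with at most $2R_N+1$ vertices in total. This has probability $N^{-1+o(1)}$. Markov's inequality completes the proof.
\end{proof}

\end{document}
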